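\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{Def}[lemma]{Definition}
\newtheorem{Thm}[lemma]{Theorem}
\newtheorem{Cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\QGr}{QGr}
\DeclareMathOperator{\Tors}{Tors}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\GKdim}{GKdim}
\DeclareMathOperator{\Kdim}{Kdim}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TR}{TR}
\DeclareMathOperator{\Num}{Num}
\def\NN{{\mathbb N}}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\CC{{\mathbb C}}
\def\cA{{\mathcal A}}
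\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cH{{\mathcal H}}
\def\cO{{\mathcal O}}
\def\sM{{\mathscr M}}
\def\fm{{\mathfrak m}}
\def\Lotimes{\otimes^{L}}

\title[Hilbert series and GK-dimension.]{Hilbert series and GK-dimension of
noncommutative homogeneous coordinate rings.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Two long-standing questions about a right Noetherian graded algebra $A$ are:
1) Is its Hilbert series rational? 2) Is its Gelfand--Kirillov dimension finite,
and an integer? We answer both positively, over every field, when $A$ satisfies
the Artin--Zhang condition $\chi$ and has finite cohomological dimension. This
covers every algebra with a balanced dualizing complex, and in particular every
Noetherian AS-Gorenstein algebra.

We first show, with no smoothness assumption, that the perfect complexes over
$\QGr A$ have finite-dimensional Hochschild homology in each degree. From this we
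deduce that the numerical Grothendieck group of $\QGr A$ is free of finite rank.
Finally, we show that all finitely generated graded modules have Hilbert
quasi-polynomials with a common period, and that this rank bounds their
GK-dimensions.
\end{abstract}

\maketitle

\section{Introduction.}

In this paper $k$ is a field of arbitrary characteristic, and a graded algebra is
a finitely generated $\NN$-graded $k$-algebra with finite-dimensional components.

Dimension and degree enter projective geometry through the Hilbert polynomial. In
noncommutative projective geometry the scheme $\Proj A$ is replaced by the
category $\QGr A$ of graded right modules modulo torsion. Here the existence of
Hilbert polynomials has been established one class of algebras at a time.

Path algebras form one such class, and their growth is governed by Ufnarovskii's
criterion \cite{U}. When $kQ$ has finite GK-dimension, Holdaway \cite{H} shows
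that the Grothendieck group of $\QGr kQ$ is free of finite rank, with one
generator for each isomorphism class of simple objects, and that the category
determines $\GKdim kQ$. He also notes that a Noetherian path algebra has
GK-dimension at most one. These results come from the combinatorics of the quiver.
Our aim is to obtain finiteness statements of the same kind for the coordinate
rings of the general theory of Artin and Zhang \cite{AZ}.

Stephenson and Zhang \cite{SZ} proved that a right Noetherian graded algebra has
subexponential growth, and asked whether its GK-dimension must be finite. It is
also an open question whether its Hilbert series must be rational; see for
instance \cite{P2}. Rationality is known for connected Noetherian algebras of
finite global dimension and their quotients, for connected Noetherian algebras
with enough normal elements (see \cite{SZ,JZ}), for twisted homogeneous coordinate
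rings of $\sigma$-ample line bundles \cite{AV,Kee}, and for universally coherent
algebras \cite{P1}. To our knowledge both questions were open even for Noetherian
AS-Gorenstein algebras.

Two examples show what a general argument must overcome. The enveloping algebra of
the positive Witt algebra over $\CC$ has finite-dimensional $\Tor_i(\CC,\CC)$ for
all $i$ \cite{Gon}, but its Hilbert series is $\prod_{n\geq1}(1-t^n)^{-1}$. So a
resolution of finite type is not enough. On the other hand, some twisted
homogeneous coordinate rings of abelian surfaces have GK-dimension $5$, and all of
their proper graded quotients are finite-dimensional \cite{RRZ}. So one cannot use
induction on hyperplane sections, and the GK-dimension can exceed the
cohomological dimension by more than one.

The two conditions in the next theorem are the noncommutative forms of Serre's
finiteness theorem and Grothendieck's vanishing theorem. They are recalled in
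Section \ref{sec.notation}.

\begin{Thm}[See Theorem \ref{thm.noeth}] \label{thm.main1}
Let $A$ be a right Noetherian graded algebra which satisfies $\chi$ and has finite
cohomological dimension. There are integers $N\geq 1$ and $\rho\geq 0$ such that
every finitely generated graded right module $M$ has Hilbert series
$$
H_M(t)=\frac{p_M(t)}{(1-t^N)^{\rho}},\qquad p_M(t)\in\ZZ[t,t^{-1}].
$$
In particular, $\dim_k M_n$ is a quasi-polynomial for $n\gg0$, and $\GKdim M$ is
an integer no larger than $\rho$.
\end{Thm}

\begin{Cor}[See Theorem \ref{thm.gor}] \label{cor.main}
A connected Noetherian algebra with a balanced dualizing complex has rational
Hilbert series, finite integral GK-dimension and finite Krull dimension. This
holds in particular for every Noetherian AS-Gorenstein algebra.
\end{Cor}

The integer $\rho$ is an invariant of the category $\QGr A$. Its finiteness does
not need the Noetherian hypothesis, and we prove it in the following setting.
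Write $\cO$ for the image of $A$ in $\QGr A$, and put
$H^i(\sM)=\Ext^i_{\QGr A}(\cO,\sM)$.

\begin{Def} \label{def.cf}
An object $\sM$ of $\QGr A$ has {\bf finite cohomology} if $H^i(\sM(n))$ is
finite-dimensional for all $i$ and $n$. A connected graded algebra $A$ is {\bf
cohomologically finite} if:
\begin{enumerate}
\item[(C1)] $\Tor^A_i(k,k)$ is finite-dimensional for every $i$.
\item[(C2)] There is a $d$ such that $H^i(\sM)=0$ for all $i>d$ and all
$\sM\in\QGr A$.
\item[(C3)] $\cO$ has finite cohomology.
\end{enumerate}
\end{Def}

Let $\Perf(\QGr A)$ be the thick subcategory of $D(\QGr A)$ generated by the
$\cO(n)$, regarded as a dg category. The {\bf numerical Grothendieck group}
$\Num(\QGr A)$ is the group generated by the objects with finite cohomology, two
combinations being identified when they have the same Euler pairing with every
perfect complex.

\begin{Thm}[See Theorem \ref{thm.HH}] \label{thm.main2}
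If $A$ is cohomologically finite, then $\HH_i(\Perf(\QGr A))$ is
finite-dimensional for every $i$.
\end{Thm}

\begin{Thm}[See Theorem \ref{thm.num}] \label{thm.main3}
If $A$ is cohomologically finite, then $\Num(\QGr A)$ is a free abelian group of
finite rank.
\end{Thm}

The rank in Theorem \ref{thm.main3} is the $\rho$ of Theorem \ref{thm.main1}. The
degree shift acts on $\Num(\QGr A)$, and its characteristic polynomial gives a
linear recurrence satisfied by all Hilbert functions in large degree.

The idea behind Theorem \ref{thm.main2} is as follows. The minimal resolution of
$k$ expresses $\cO(n)$ through $\cO(n-1),\cO(n-2),\ldots$. This resolution is
usually infinite, so it gives no relation in the Grothendieck group. By (C2),
however, only finitely many of its terms can affect a given Hochschild homology
group. That group is therefore spanned by cycles involving a bounded number of
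consecutive $\cO(n)$.

Several ingredients are borrowed. Sections \ref{sec.notation} and \ref{sec.perf}
follow Bondal and Van den Bergh \cite{BV}. The computation of Euler pairings on
Hochschild homology is Shklyarov's Riemann--Roch theorem \cite{Shk}, of which we
need only the formal part. For smooth and proper dg categories, finite generation
of the numerical Grothendieck group is due to Tabuada \cite{Tab}, who used
topological periodic cyclic homology in characteristic $p$. Our categories are
generally not smooth, and their total Hochschild homology can be
infinite-dimensional. In characteristic $p$ we instead bound the lengths of the
groups $\pi_0\TR^n$ of Hesselholt and Madsen \cite{HM}, which involve only
finitely many Hochschild degrees.

We do not settle the two questions for all right Noetherian algebras. Each of the
two conditions in Theorem \ref{thm.main1} can fail for such an algebra
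\cite{StZ,Sie}, and our proof uses both.

\section{Notation and Conventions.} \label{sec.notation}

\subsection{Graded algebras.}
A graded algebra is {\bf connected} if $A_0=k$. Modules are right modules, $\Gr A$
is the category of $\ZZ$-graded modules, and $M(n)_i=M_{n+i}$. The groups $\Ext_A$
and $\Tor^A$ carry their internal gradings. The Hilbert series of a graded vector
space with finite-dimensional components is $H_M(t)=\sum_n(\dim M_n)t^n$. For a
nonzero finitely generated graded module,
$$
\GKdim M=\limsup_{n\to\infty}\frac{\log\sum_{i\leq n}\dim M_i}{\log n};
$$
see \cite[Chapter 6]{KL}. A function on $\ZZ$ is a {\bf quasi-polynomial} of
period $N$ if it is a polynomial on each residue class modulo $N$.

\subsection{The quotient category.}
A module is torsion if each of its elements is killed by some $A_{\geq r}$. Such
modules form a localizing subcategory $\Tors A$, and $\QGr A=\Gr A/\Tors A$. As in
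\cite{H}, the quotient functor is written $\pi^*$ and its right adjoint $\pi_*$.
The functor $\pi^*$ is exact and preserves direct sums, and
$\pi^*\pi_*\cong\operatorname{id}$. We have $\cO=\pi^*A$.

\subsection{Cohomology.}
We say that $A$ has {\bf finite cohomological dimension} if (C2) holds. Put
$H^i_\fm(M)=\varinjlim_r\Ext^i_A(A/A_{\geq r},M)$.

Suppose $A$ is right Noetherian, or is connected and satisfies (C1). By
\cite[Section 7]{AZ} and \cite[Section 4.1]{BV} respectively,
$$
\bigoplus_{n\in\ZZ}H^i(\pi^*M(n))\cong\varinjlim_r\Ext^i_A(A_{\geq r},M).
$$
Each $A_{\geq r}$ has a resolution by finitely generated free modules, so the
functors $H^i$ commute with direct sums. There is also an exact sequence
\begin{equation} \label{eq.four}
0\to H^0_\fm(M)_n\to M_n\to H^0(\pi^*M(n))\to H^1_\fm(M)_n\to0,
\end{equation}
together with isomorphisms
\begin{equation} \label{eq.higher}
H^i(\pi^*M(n))\cong H^{i+1}_\fm(M)_n \qquad (i\geq1).
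\end{equation}

A right Noetherian graded algebra {\bf satisfies $\chi$} if $\Ext^i_A(A_0,M)$ is
finite-dimensional for all $i$ and all finitely generated graded $M$. In that case
each $H^i_\fm(M)$ has finite-dimensional components and vanishes in large degree
\cite[Sections 3 and 7]{AZ}. In particular, $\pi^*M$ has finite cohomology.

The next lemma allows us to include algebras which are not connected, such as
quotients of path algebras.

\begin{lemma} \label{lem.connected}
Let $A$ be right Noetherian, satisfy $\chi$, and have finite cohomological
dimension. Then $A'=k\oplus A_{\geq1}$ is cohomologically finite. Restriction of
scalars gives an equivalence $\QGr A\equiv\QGr A'$ which preserves $\cO$ and
commutes with the shift.
\end{lemma}
\begin{proof}
Let $I$ be a graded right ideal of $A'$. The right ideal $IA$ of $A$ is generated
by finitely many homogeneous $x_1,\ldots,x_s\in I$. Now
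$\sum x_iA'\subseteq I\subseteq\sum x_iA$, and the first of these has finite
codimension in the last. Hence $I$ is finitely generated. So $A'$ is right
Noetherian and satisfies (C1).

For $M\in\Gr A'$, the kernel and cokernel of $M\to M\otimes_{A'}A$ are quotients
of $\Tor_1^{A'}(M,A/A')$ and $M\otimes_{A'}(A/A')$. Both are killed by
$A_{\geq1}$. Thus the unit of the adjunction between induction and restriction is
invertible modulo torsion. So is the counit, which is split over $A'$ by the unit.
This gives the equivalence. It preserves $\cO$ because $A/A'$ is
finite-dimensional. Conditions (C2) and (C3) now pass from $A$ to $A'$.
\end{proof}

\section{Perfect complexes over $\QGr A$.} \label{sec.perf}

In Sections \ref{sec.perf}--\ref{sec.num}, $A$ is cohomologically finite and
$d\geq0$ is as in (C2). We use \cite{Kel} as a reference for dg categories.

\begin{lemma}[Compare {\cite[Section 4.2]{BV}}] \label{lem.compact}
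The objects $\cO(j)$, $j\in\ZZ$, are compact generators of the unbounded derived
category $D(\QGr A)$.
\end{lemma}
\begin{proof}
Call an object acyclic if $H^i$ vanishes on it for all $i>0$. In an exact complex
of acyclic objects, the cocycle objects satisfy
$$
H^i(Z^n)\cong H^{i+1}(Z^{n-1})\cong\cdots\cong H^{i+d}(Z^{n-d})=0\qquad(i>0).
$$
So $H^0$ takes such a complex to an exact complex. Every complex has a K-injective
resolution with injective terms. It follows that any complex of acyclic objects
computes $\RHom(\cO,-)$. Since the $H^i$ commute with direct sums, direct sums of
acyclic objects are acyclic and $\cO$ is compact. The same holds for its shifts.

If $\RHom(\cO(j),\sM)=0$ for all $j$, then $R\pi_*\sM=0$. Hence
$\sM\cong\pi^*R\pi_*\sM=0$.
\end{proof}

Consequently $\Perf(\QGr A)$ is the category of compact objects of $D(\QGr A)$.

Let $\cA$ be the $k$-linear category with object set $\ZZ$ and
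$$
\cA(i,j)=\Hom_{\Gr A}(A(i),A(j))=A_{j-i}.
$$
A graded module $M$ is the same thing as a right $\cA$-module, namely the
contravariant functor $j\mapsto M_{-j}$. The simple module $S_b=k(b)$ is supported
at the object $b$.

Take the dg quotient \cite{Dr} of the dg category of complexes over $\QGr A$ by
the exact complexes, and let $\cB$ be its full subcategory on the objects
$\cO(j)$. We label these objects by $j\in\ZZ$. The functor $\pi^*$ gives a dg
functor $\cA\to\cB$ which is the identity on objects, and
\begin{equation} \label{eq.Bcoh}
H^t\cB(i,j)=H^t(\cO(j-i)).
\end{equation}
These spaces are finite-dimensional, and they vanish unless $0\leq t\leq d$.

\begin{lemma} \label{lem.epi}
\begin{enumerate}
\item $\Perf(\QGr A)$ is the category of perfect $\cB$-modules.
\item The multiplication $\cB\Lotimes_{\cA}\cB\to\cB$ is a quasi-isomorphism.
\item $S_b\Lotimes_{\cA}\cB(i,-)$ is exact for all $b,i\in\ZZ$.
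\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{lem.compact} and Keller's Morita theorem, the functor which sends
$\sM$ to the module $j\mapsto\RHom(\cO(j),\sM)$ is an equivalence
$D(\QGr A)\equiv D(\cB)$. This gives (1).

Under this equivalence, the restriction functor $D(\cB)\to D(\cA)=D(\Gr A)$ is
$R\pi_*$. Its left adjoint $-\Lotimes_\cA\cB$ is therefore $\pi^*$. The counit
$\pi^*R\pi_*\to\operatorname{id}$ is an isomorphism, and evaluating it on the
representable $\cB$-modules gives (2). Statement (3) says that $\pi^*k(b)=0$.
\end{proof}

\section{The Hochschild homology of $\QGr A$.} \label{sec.HH}

\subsection{A small complex.}
Hochschild homology is Morita invariant, so $\HH(\Perf(\QGr A))\simeq\HH(\cB)$. By
Lemma \ref{lem.epi}(2) and the cyclic invariance of Hochschild homology with
coefficients,
\begin{equation} \label{eq.cyclic}
\HH(\cB)\simeq\HH(\cB;\cB\Lotimes_\cA\cB)\simeq
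\HH(\cA;\cB\Lotimes_\cB\cB)\simeq\HH(\cA;\cB).
\end{equation}
We have $\cA(j,j)=k$, and $\cA(i,j)=0$ for $i>j$. The normalized Hochschild
complex computing the last term of \eqref{eq.cyclic} is therefore
\begin{equation} \label{eq.C}
C=\bigoplus_{s\geq0}\ \bigoplus_{j_0<\cdots<j_s}
\cA(j_{s-1},j_s)\otimes\cdots\otimes\cA(j_0,j_1)\otimes\cB(j_s,j_0).
\end{equation}
A tensor whose last factor has cohomological degree $t$ lies in homological degree
$s-t$. The differential is, with the usual signs, the sum of the differential of
$\cB$ and the maps which compose two cyclically adjacent factors. Each such
composition deletes one of the indices $j_0,\ldots,j_s$.

It follows that for $a\leq b$ the summands with $a\leq j_0$ and $j_s\leq b$ form a
subcomplex. We denote it by $C[a,b]$.

\subsection{Finiteness.}

\begin{Thm}[Theorem \ref{thm.main2}] \label{thm.HH}
Let $m\in\ZZ$. Choose $w\geq1$ such that
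\begin{equation} \label{eq.w}
\Tor^A_s(k,k)_r=0\quad\text{whenever } s\leq m+d+1 \text{ and } r>w.
\end{equation}
Then $\dim\HH_m(\Perf(\QGr A))\leq D_m$, where
$$
D_m=\sum_{s\geq0}\ \sum_{0\leq j_0<\cdots<j_s<w}
\dim H^{s-m}(\cO(j_0-j_s))\prod_{l=1}^{s}\dim A_{j_l-j_{l-1}}<\infty.
$$
In particular, this homology group is zero when $m<-d$.
\end{Thm}

An integer $w$ as in \eqref{eq.w} exists by (C1). The main step of the proof is
the following lemma.

\begin{lemma} \label{lem.window}
If $b-a\geq w$, then $H_m(C[a,b-1])\to H_m(C[a,b])$ is surjective.
\end{lemma}
\begin{proof}
Let $G$ be the normalized bar complex computing $S_b\Lotimes_\cA\cB(b,-)$. It is
exact by Lemma \ref{lem.epi}(3). Explicitly,
$$
G=\bigoplus_{s\geq0}\ \bigoplus_{j_0<\cdots<j_s=b}
\cA(j_{s-1},j_s)\otimes\cdots\otimes\cA(j_0,j_1)\otimes\cB(b,j_0).
$$
Its differential is that of \eqref{eq.C} with one term omitted. The omitted term
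is the composition which deletes $j_s=b$, and it vanishes in $G$ because
$A_{\geq1}$ kills $S_b$.

For $r\geq0$, let $G_r\subseteq G$ be the subcomplex of summands with
$j_0\geq b-r$. In the quotient $C[a,b]/C[a,b-1]$, only the summands with $j_s=b$
survive, and the composition deleting $b$ becomes zero. Hence
\begin{equation} \label{eq.quot}
C[a,b]/C[a,b-1]\cong G_{b-a}.
\end{equation}

Let $r\geq1$. In $G_r/G_{r-1}$ we have $j_0=b-r$, and the composition deleting
$j_0$ also becomes zero. This quotient is therefore the tensor product of
$\cB(b,b-r)$ with the part of internal degree $r$ of the reduced bar complex of
$A$. By \eqref{eq.Bcoh} and the K\"unneth formula,
$$
H_i(G_r/G_{r-1})\cong\bigoplus_{s-t=i}\Tor^A_s(k,k)_r\otimes H^t(\cO(-r)).
$$
Suppose $r>w$. A nonzero summand has $s\geq m+d+2$ by \eqref{eq.w}, and $t\leq d$
by (C2). So this homology vanishes for $i\leq m+1$.

The complex $G$ is the union of the $G_r$, and $b-a\geq w$. It follows that
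$H_{m+1}(G/G_{b-a})=0$. Since $G$ is exact, $H_m(G_{b-a})=0$. The lemma now
follows from \eqref{eq.quot} and the long exact homology sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.HH}.]
The complex $C[a,a+w-1]$ has a finite filtration by the index $s$. By
\eqref{eq.Bcoh}, the $m$-th homology groups of its graded pieces have total
dimension $D_m$, whatever the value of $a$. So
$\dim H_m(C[a,a+w-1])\leq D_m$.

Repeated use of Lemma \ref{lem.window} gives $\dim H_m(C[a,b])\leq D_m$ whenever
$b-a\geq w$. Now $H_m(C)$ is the direct limit of the spaces $H_m(C[-n,n])$ for
$n\geq w$. A direct limit of spaces of dimension at most $D_m$ has dimension at
most $D_m$. By \eqref{eq.cyclic}, this proves the theorem.
\end{proof}

\begin{example}
For $A=k[x,y]$ we can take $d=1$ and $w=2$. The terms with $s=0$ contribute $2$ to
$D_0$. The term with $s=1$ contributes $2\dim H^1(\cO(-1))=0$. So $D_0=2$, which
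is the dimension of $\HH_0$ of the projective line.
\end{example}

\section{The numerical Grothendieck group of $\QGr A$.} \label{sec.num}

\subsection{The Euler pairing.}
Let $E\in\Perf(\QGr A)$ and let $\sM$ have finite cohomology. By (C2), the complex
$\RHom(E,\sM)$ has finite-dimensional total cohomology when $E=\cO(j)$, and hence
for every $E$. Put
$$
\langle E,\sM\rangle=\sum_i(-1)^i\dim\Ext^i(E,\sM).
$$

\begin{Def}
$\Num(\QGr A)$ is the subgroup of $\Hom(K_0(\Perf(\QGr A)),\ZZ)$ generated by the
functions $\langle-,\sM\rangle$, where $\sM$ has finite cohomology. Its rank is
denoted by $\rho(\QGr A)$.
\end{Def}

The perfect complexes are the compact objects of $D(\QGr A)$. An object $\sM$ has
finite cohomology exactly when $\RHom(E,\sM)$ has finite-dimensional total
cohomology for all compact $E$. So this group depends only on the $k$-linear
category $\QGr A$.

\begin{Thm}[Theorem \ref{thm.main3}] \label{thm.num}
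The group $\Num(\QGr A)$ is free of finite rank. If $k$ has characteristic zero,
then $\rho(\QGr A)\leq\dim\HH_0(\Perf(\QGr A))$.
\end{Thm}

\subsection{Proof of Theorem \ref{thm.num}.}
We will find an integer $D$ with the following property:
\begin{equation} \label{eq.claim}
\text{if }\Gamma=\bigl(\langle E_a,\sM_b\rangle\bigr)_{1\leq a,b\leq r}
\text{ has nonzero determinant, then } r\leq D.
\end{equation}
This suffices. Indeed, take such a matrix of the largest possible size $r$. Any
matrix obtained by adding one more $E$ and one more $\sM$ is singular. So every
function $\langle-,\sM\rangle$ is a rational linear combination of the
$\langle-,\sM_b\rangle$. Evaluation at $E_1,\ldots,E_r$ therefore embeds
$\Num(\QGr A)$ in $\ZZ^r$.

Let $\Perf(k)$ be the dg category of complexes of vector spaces with
finite-dimensional total cohomology. Each $\sM_b$ defines a $k$-linear dg functor
$$
F_b\colon\Perf(\QGr A)\to\Perf(k),\qquad F_b(E)=\RHom(E,\sM_b)^*.
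$$
The Euler characteristic of $F_b(E_a)$ is $\langle E_a,\sM_b\rangle$.

\subsubsection{Characteristic zero.}
For a dg category $\cC$ of perfect modules there is a Chern character
$\operatorname{ch}\colon K_0(\cC)\to\HH_0(\cC)$, natural in dg functors. For
$\cC=\Perf(k)$ we have $\HH_0(\cC)=k$, and $\operatorname{ch}$ is the Euler
characteristic; see \cite{Shk}. Hence $\Gamma$ is the matrix of the composite
$$
k^r\to\HH_0(\Perf(\QGr A))\to k^r,
$$
in which the first map is given by the $\operatorname{ch}(E_a)$ and the second by
the $\HH_0(F_b)$. Since $\det\Gamma\neq0$ in $k$, we get $r\leq\dim\HH_0$. This
dimension is finite by Theorem \ref{thm.HH}.

\subsubsection{Characteristic $p$.}
Here the argument above only controls $\Gamma$ modulo $p$. We replace it by one
which controls $\Gamma$ modulo $p^n$ for every $n$.

Let $K$ be the perfect closure of $k$. Put $\cA_K=\cA\otimes_kK$ and
$\cB_K=\cB\otimes_kK$, and let $\cC$ be the dg category of perfect
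$\cB_K$-modules. Extension of scalars preserves Lemma \ref{lem.epi}(2) and the
vanishing of $H^t\cB(i,j)$ for $t>d$. It also gives
$\HH_i(\cC/K)=\HH_i(\cB)\otimes_kK$, which is finite-dimensional by Theorem
\ref{thm.HH}. Regard the $E_a$ and $\sM_b$ as $\cB$-modules and extend their
scalars. We obtain objects $E_a\in\cC$ and $K$-linear dg functors
$F_b\colon\cC\to\Perf(K)$ with the same matrix $\Gamma$.

We use the following standard facts about topological Hochschild homology over the
perfect field $K$. See \cite{HM} for the computations, \cite{BM} for the extension
to dg categories, and \cite{AMN,NS} for the module structures. The ring of Witt
vectors of length $n$ is written $W_n(K)$.

\begin{enumerate}
\item[(T1)] $\THH(\cC)$ is a $\THH(K)$-module in cyclotomic spectra, and
$\TR^n(\cC)$ is a $\TR^n(K)$-module. These constructions are Morita invariant and
functorial in $K$-linear dg functors.

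\item[(T2)] We have $\THH_*(K)=K[u]$ with $u$ in degree $2$, and
$$\THH(\cC)\otimes_{\THH(K)}K\simeq\HH(\cC/K).$$
So multiplication by $u$ gives a cofibre sequence of $\THH(K)$-modules
$$
\Sigma^2\THH(\cC)\to\THH(\cC)\to\HH(\cC/K).
$$

\item[(T3)] We have $\pi_0\TR^n(K)=W_n(K)$. There is a natural trace map
$K_0(\cC)\to\pi_0\TR^n(\cC)$. For $\cC=\Perf(K)$ it is the unit map
$\ZZ\to W_n(K)$.

\item[(T4)] With $\TR^0=0$, there is a cofibre sequence of $\TR^n(K)$-modules
$$
\THH(\cC)_{hC_{p^{n-1}}}\to\TR^n(\cC)\to\TR^{n-1}(\cC),
$$
where $C_{p^{n-1}}$ is the cyclic group of order $p^{n-1}$. The ring $W_n(K)$ acts
on $\pi_*\TR^{n-1}(\cC)$ through the restriction $W_n(K)\to W_{n-1}(K)$. The
homotopy orbit spectral sequence
$$
H_s(C_{p^{n-1}},\THH_t(\cC))\Rightarrow
\pi_{s+t}\bigl(\THH(\cC)_{hC_{p^{n-1}}}\bigr)
$$
is one of $W_n(K)$-modules. The action on the left side is through the iterated
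Frobenius $W_n(K)\to K$, $(x_0,x_1,\ldots)\mapsto x_0^{p^{n-1}}$.
\end{enumerate}

\begin{lemma} \label{lem.THH}
The $K$-vector space $\THH_i(\cC)$ is finite-dimensional for all $i$, and is zero
for $i<-d$.
\end{lemma}
\begin{proof}
Cyclic invariance holds for $\THH$ as well \cite{BM}. So the argument of
\eqref{eq.cyclic} gives $\THH(\cC)\simeq\THH(\cA_K;\cB_K)$. This is the
realization of a simplicial spectrum. Each of its terms is a sum of smash products
in which one factor is a morphism spectrum of $\cB_K$ and the others are morphism
spectra of $\cA_K$. The factor from $\cB_K$ has no homotopy below degree $-d$, and
the other factors are connective. Hence $\THH_i(\cC)=0$ for $i<-d$.

By (T2),
$$
\dim\THH_i(\cC)\leq\dim\THH_{i-2}(\cC)+\dim\HH_i(\cC/K).
$$
Finiteness follows by induction on $i$.
\end{proof}

Put $D=\sum_{s=0}^d\dim_K\THH_{-s}(\cC)$.

\begin{lemma} \label{lem.TR}
The $W_n(K)$-module $\pi_0\TR^n(\cC)$ has length at most $nD$.
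\end{lemma}
\begin{proof}
The periodic resolution shows that every homology group of a finite cyclic group
with coefficients in a module $V$ is a subquotient of $V$. So in the spectral
sequence of (T4), the terms of total degree zero have total $K$-dimension at most
$D$. The spectral sequence converges by Lemma \ref{lem.THH}.

Since $K$ is perfect, the Frobenius $W_n(K)\to K$ is surjective, and
$K$-dimension agrees with length over $W_n(K)$. Thus
$\pi_0(\THH(\cC)_{hC_{p^{n-1}}})$ has length at most $D$. The restriction
$W_n(K)\to W_{n-1}(K)$ is also surjective. The lemma follows from the cofibre
sequence in (T4) by induction on $n$.
\end{proof}

By (T1) and (T3), the traces of the $E_a$ and the maps $\pi_0\TR^n(F_b)$ give
$W_n(K)$-linear maps
$$
W_n(K)^r\to\pi_0\TR^n(\cC)\to W_n(K)^r
$$
whose composite has matrix $\Gamma$. Let $p^v$ be the largest power of $p$
dividing $\det\Gamma$. Since $W_n(K)=W(K)/p^n$ and $W(K)$ is a discrete valuation
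ring with uniformizer $p$, the Smith normal form of $\Gamma$ shows that the image
of the composite has length at least $nr-v$. Lemma \ref{lem.TR} now gives
$$
nr-v\leq nD\qquad\text{for all }n\geq1.
$$
Hence $r\leq D$. This proves \eqref{eq.claim} and completes the proof of Theorem
\ref{thm.num}. \qed

\section{Hilbert series.} \label{sec.hilb}

In this section $A$ is either cohomologically finite or as in Theorem
\ref{thm.main1}. By Lemma \ref{lem.connected}, Theorem \ref{thm.num} applies to
$\QGr A$ in both cases. Write $\rho=\rho(\QGr A)$.

Since $\langle E,\sM(1)\rangle=\langle E(-1),\sM\rangle$, the shift induces an
automorphism $\sigma$ of $\Num(\QGr A)\cong\ZZ^\rho$. Put
$$
f(t)=\det(1-t\sigma)=c_0+c_1t+\cdots+c_\rho t^\rho\in\ZZ[t].
$$
Then $c_0=1$ and $c_\rho=\pm1$. For $\sM$ with finite cohomology, let
$$
h_\sM(n)=\langle\cO,\sM(n)\rangle=\sum_i(-1)^i\dim H^i(\sM(n)).
$$

\begin{Thm} \label{thm.rec}
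\begin{enumerate}
\item If $\sM$ has finite cohomology, then $\sum_{i=0}^\rho c_ih_\sM(n-i)=0$ for
all $n\in\ZZ$.
\item Let $M$ be a finitely generated graded module such that each $H^i_\fm(M)$
has finite-dimensional components and vanishes in large degree. Then $f(t)H_M(t)$
is a Laurent polynomial, so $H_M(t)$ is a rational function. The expansion of this
rational function at $t=\infty$ is $\sum_i(-1)^iH_{H^i_\fm(M)}(t)$.
\end{enumerate}
\end{Thm}
\begin{proof}
By the Cayley--Hamilton theorem, $\sum_ic_i\sigma^{n-i}=0$. Apply this operator to
the class of $\sM$ and evaluate at $\cO$ to get (1).

For (2), the formulas \eqref{eq.four} and \eqref{eq.higher} show that $\pi^*M$ has
finite cohomology, that $H^i_\fm(M)=0$ for $i>d+1$, and that
\begin{equation} \label{eq.GS}
\dim M_n-h_{\pi^*M}(n)=\sum_i(-1)^i\dim H^i_\fm(M)_n\qquad(n\in\ZZ).
\end{equation}
By (1), the doubly infinite series $\sum_nh_{\pi^*M}(n)t^n$ is annihilated by
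$f(t)$. Therefore
$$
f(t)H_M(t)=f(t)\sum_i(-1)^iH_{H^i_\fm(M)}(t).
$$
The exponents occurring on the left are bounded below, and those on the right are
bounded above. So both sides are the same Laurent polynomial.
\end{proof}

\begin{Cor}
Let $A$ be cohomologically finite, and suppose each $H^i_\fm(A)$ vanishes in large
degree. Then $H_A(t)$ is rational. Either $A$ has finite integral GK-dimension, or
it grows exponentially and its growth rate is an algebraic integer.
\end{Cor}
\begin{proof}
By (C3), Theorem \ref{thm.rec}(2) applies to $M=A$. The reciprocals of the poles
of $H_A(t)$ are nonzero algebraic integers, and they are closed under Galois
conjugation. If one of them has absolute value greater than $1$, then $A$ grows
exponentially. Its growth rate is the largest of their absolute values, which is
an algebraic integer. Otherwise they are all roots of unity, by Kronecker's
theorem, and $\dim A_n$ is a quasi-polynomial for $n\gg0$.
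\end{proof}

\section{Noetherian algebras.} \label{sec.noeth}

\subsection{Hilbert quasi-polynomials.}
We need the following theorem of Stephenson and Zhang.

\begin{Thm}[\cite{SZ}] \label{thm.SZ}
If $A$ is a right Noetherian graded algebra, then
$\limsup_n(\dim A_n)^{1/n}\leq1$.
\end{Thm}

\begin{Thm}[Theorem \ref{thm.main1}] \label{thm.noeth}
Let $A$ be a right Noetherian graded algebra which satisfies $\chi$ and has finite
cohomological dimension, and put $\rho=\rho(\QGr A)$. There is an $N\geq1$ such
that the following hold for every nonzero finitely generated graded module $M$.
\begin{enumerate}
\item $h_{\pi^*M}$ is a quasi-polynomial of period $N$ and degree less than
$\rho$. It agrees with $\dim M_n$ for $n\gg0$.
\item $(1-t^N)^\rho H_M(t)\in\ZZ[t,t^{-1}]$.
\item $\GKdim M$ is an integer no larger than $\rho$. It equals the order of the
pole of $H_M(t)$ at $t=1$.
\end{enumerate}
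\end{Thm}
\begin{proof}
Let $\cH$ be the group of functions $\ZZ\to\ZZ$ generated by the $h_{\pi^*M}$,
where $M$ is finitely generated. It is a torsion-free quotient of a subgroup of
$\Num(\QGr A)$. So it is free of rank at most $\rho$. The translation
$(Th)(n)=h(n+1)$ is an automorphism of $\cH$.

By $\chi$ and \eqref{eq.GS}, we have $h_{\pi^*M}(n)=\dim M_n$ for $n\gg0$. As $M$
is a quotient of a finitely generated free module, Theorem \ref{thm.SZ} gives
\begin{equation} \label{eq.subexp}
\limsup_{n\to\infty}|h(n)|^{1/n}\leq1\qquad\text{for all }h\in\cH\otimes\CC.
\end{equation}
Here $\cH\otimes\CC$ is regarded as a space of functions $\ZZ\to\CC$. This is
legitimate because integer-valued functions which are independent over $\ZZ$ are
independent over $\CC$.

An eigenvector of $T$ with eigenvalue $\lambda$ is a nonzero multiple of the
function $n\mapsto\lambda^n$. So $|\lambda|\leq1$ by \eqref{eq.subexp}. The
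characteristic polynomial of $T$ is monic with integer coefficients and nonzero
constant term. By Kronecker's theorem, its roots are roots of unity. Hence
$(T^N-1)^\rho=0$ on $\cH$ for some $N\geq1$. This gives (1), and (2) follows.

For (3), there is nothing to prove if $M$ is finite-dimensional. Otherwise let
$e-1$ be the degree of $h_{\pi^*M}$. This quasi-polynomial is nonnegative for
$n\gg0$, so $\sum_{i\leq n}\dim M_i\sim cn^e$ with $c>0$. Thus $\GKdim M=e\leq\rho$,
and $H_M(t)$ has a pole of order $e$ at $t=1$.
\end{proof}

In particular, the GK-dimensions of all such coordinate rings of a given category
are bounded by one invariant of that category. This is the counterpart of the
result in \cite{H} that $\QGr kQ$ determines $\GKdim kQ$. One cannot expect the
category to determine the GK-dimension here, since an abelian surface can have
twisted homogeneous coordinate rings of GK-dimensions $3$ and $5$ \cite{AV}.

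\begin{Cor} \label{cor.kdim}
Let $A$ be as in Theorem \ref{thm.noeth}.
\begin{enumerate}
\item Every nonzero finitely generated $A$-module, graded or not, has integral
GK-dimension.
\item The Krull dimension of every nonzero finitely generated graded module $M$
satisfies $\Kdim M\leq\GKdim M$.
\item Every chain of prime ideals of $A$ has length at most $\GKdim A$.
\end{enumerate}
\end{Cor}
\begin{proof}
(1) Filter $M=\sum m_iA$ by the subspaces $\sum m_iA_{\leq n}$. The associated
graded module is finitely generated and has the same growth as $M$. Now apply
Theorem \ref{thm.noeth}(3).

(2) Let $e=\GKdim M$. For a graded subquotient $L$ of $M$, put
$$
\mu(L)=\lim_{t\to1}(1-t)^eH_L(t).
$$
This function is additive on short exact sequences. By Theorem \ref{thm.noeth},
its values are nonnegative elements of $N^{-\rho}\ZZ$, and it is positive on the
nonzero subquotients of GK-dimension $e$. So a descending chain of graded
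submodules of $M$ has at most $N^\rho\mu(M)$ nonzero factors of GK-dimension $e$.
By induction on $e$, the lattice of graded submodules has deviation at most $e$.

Taking components of highest degree maps the lattice of all submodules of $M$ to
the lattice of graded submodules. This map preserves strict inclusions because the
grading of $M$ is bounded below. Hence $\Kdim M\leq e$.

(3) Let $P\subsetneq P'$ be prime ideals. By Goldie's theorem, $P'/P$ contains a
regular element of $A/P$. So $\GKdim A/P'\leq\GKdim A/P-1$ by
\cite[Proposition 3.15]{KL}.
\end{proof}

\subsection{Gorenstein algebras.}
A connected algebra $A$ which is Noetherian on both sides is {\bf AS-Gorenstein}
of type $(g,\ell)$ if the following holds on each side: $A$ has finite injective
dimension, $\Ext^i_A(k,A)=0$ for $i\neq g$, and $\Ext_A^g(k,A)\cong k(\ell)$. No
growth condition is imposed.

Such an algebra has a balanced dualizing complex \cite{Y}. By Van den Bergh's
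theorem \cite[Theorem 6.3]{VdB}, a connected Noetherian algebra has a balanced
dualizing complex if and only if both it and its opposite satisfy $\chi$ and have
finite cohomological dimension.

\begin{Thm}[Corollary \ref{cor.main}] \label{thm.gor}
Let $A$ be a connected Noetherian algebra with a balanced dualizing complex. Then
Theorem \ref{thm.noeth} and Corollary \ref{cor.kdim} hold for both left and right
$A$-modules. If $A$ is AS-Gorenstein of type $(g,\ell)$, then in addition
$$
H_A(t^{-1})=(-1)^gt^{\ell}H_A(t)\quad\text{in }\QQ(t),
$$
and $\GKdim A\equiv g\pmod 2$.
\end{Thm}
\begin{proof}
The first statement follows from the results just quoted. Suppose $A$ is
AS-Gorenstein, and filter $A/A_{\geq r}$ by degree. We find that
$\Ext^i_A(A/A_{\geq r},A)=0$ for $i\neq g$, and that $\Ext^g_A(A/A_{\geq r},A)$
has Hilbert series $\sum_{j<r}(\dim A_j)t^{-j-\ell}$. Moreover, the maps in the
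direct system are injective.

So $H^g_\fm(A)$ is the only nonzero local cohomology module of $A$, and its
Hilbert series is $t^{-\ell}H_A(t^{-1})$. The functional equation now follows from
Theorem \ref{thm.rec}(2).

Finally, let $e=\GKdim A$. As $t\to1$ we have $H_A(t)\sim\mu(1-t)^{-e}$ with
$\mu\neq0$, and therefore $H_A(t^{-1})\sim(-1)^e\mu(1-t)^{-e}$. The functional
equation gives $(-1)^e=(-1)^g$.
\end{proof}

The identity of rational functions in Theorem \ref{thm.rec}(2) appears as a
hypothesis in the noncommutative version of Stanley's theorem due to J\o rgensen
and Zhang \cite{JZ}. By the results above, it holds for every finitely generated
graded module over a connected Noetherian algebra with a balanced dualizing
complex.

\end{document}
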